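\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The order of growth of chromatic numbers of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\chi(S^n_R)$ be the chromatic number of the unit distance graph on the $n$-dimensional sphere of radius $R$. For every fixed $1/2<R<\sqrt3/2$ we determine it up to a constant factor: it has order $n^{3/2}(2R)^n$. The color classes are not assumed to be measurable. For all larger radii we reduce the subexponential factor in the best known upper bound. The same construction gives $\chi(\R^n)=O(n(3\sqrt3/2)^n)$.
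\end{abstract}

\section{Introduction}

For a subset $X$ of a Euclidean space, the \emph{chromatic number} $\chi(X)$ is the least number of parts in a partition of $X$ such that no part contains two points at distance~1. For many years the best estimates for the whole space were
$$(1.239+o(1))^n\le\chi(\R^n)\le(3+o(1))^n,$$
due to Raigorodskii~\cite{Ra1} and to Larman and Rogers~\cite{LR}. Both have recently been improved. Davies~\cite{Da1} raised the lower base to 2, and the upper base is now $3\sqrt3/2$ by the work of Hoffman and of Davies (see \cite{Da1}, \cite{Da2}).

Our subject is the sphere $S^n_R\subset\R^{n+1}$ of a fixed radius $R>1/2$. Lov\'asz~\cite{Lo} confirmed the conjecture of Erd\H{o}s that $\chi(S^n_R)$ is unbounded in $n$. Raigorodskii~\cite{Ra2} showed that the growth is exponential; see also Kostina~\cite{Ko}. For $R=1/\sqrt2$, the recent proof of the double cap conjecture~\cite{IGP} shows that measurable colorings need $(\sqrt2+o(1))^n$ colors.

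On the other side, the covering theorem of Rogers~\cite{Ro} gives $\chi(S^n_R)\le(2R+o(1))^n$. Prosanov~\cite{Pr} obtained a base smaller than $\min(2R,3)$ for every $R>\sqrt5/2$. Bikeev, Voronov and Raigorodskii~\cite{BVR} adapted the construction of Davies and proved that $\chi(S^n_R)\le(\xi_R+o(1))^n$, where
$$\xi_R=\begin{cases}
2R,& \frac12<R\le\frac{\sqrt3}{2},\\[2pt]
\frac{3\sqrt3}{2}\left(1-\frac1{4R^2}\right),& R>\frac{\sqrt3}{2}.
\end{cases}$$
In both ranges the proofs give $O(n^{3/2}\log n)\,\xi_R^n$. We prove the following.

\begin{theorem}
For every $R>1/2$ there are constants $c,C>0$ such that for all $n\ge1$:

{\rm (i)} if $R<\sqrt3/2$, then
$$c\,n^{3/2}(2R)^n\le\chi(S^n_R)\le C\,n^{3/2}(2R)^n;$$

{\rm (ii)} if $R=\sqrt3/2$, then the upper bound in {\rm (i)} holds;

{\rm (iii)} if $R>\sqrt3/2$, then $\chi(S^n_R)\le C\,n\,\xi_R^n$.
\end{theorem}

Part (i) is the main result. Its range cannot be extended beyond $\sqrt3/2$, because there $\xi_R<2R$. The proof also shows that, in this range, the supremum of the measures of sets without distance~1 has order $n^{-1/2}(2R)^{-n}$. Thus the chromatic number exceeds the volume bound by a factor of order exactly $n$.

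The upper bound has a Euclidean counterpart.

\begin{theorem}
There is an absolute constant $C$ such that $\chi(\R^n)\le C\,n\,(3\sqrt3/2)^n$.
\end{theorem}

In part (iii) and in Theorem 2 the gain is in the subexponential factor only. We neither lower the bases $\xi_R$ and $3\sqrt3/2$ nor prove that they are optimal. The order of growth for $R\ge\sqrt3/2$ is left open.

Section 2 outlines the argument and names the sources of its ideas. Section 3 collects notation and known results. Theorem 1 is proved in Section 4, and Theorem 2 in Section 5.

\section{Summary of the technique}

The upper bounds of \cite{Pr} and \cite{BVR} come from covering the sphere with copies of one large set without distance~1. The covering costs a factor $n\log n$. We use the trimmed random caps of \cite{Da1} and \cite{BVR}, but we color in rounds. As in the work of Dumer~\cite{Du}, the objects to be covered are caps of radius about $n^{-1/2}$. When the uncolored set is sparse, a cap contains few nearly opposite pairs of uncolored points, so the next round may use larger caps. The costs of the rounds decrease rapidly and add up to $O(n)$.

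The lower bound has three parts. The central one is a structure theorem. For $R<\sqrt3/2$, a measurable set without distance~1 is, up to an exponentially small error, a union of boundedly many sets of diameter at most $1+O(1/n)$. We derive this from an inequality for two sets that miss one inner product, which in turn follows from the sharp Hausdorff--Young inequality.

Next we show that sets of this diameter cannot cover the sphere, even with an exponentially small error, unless their number is at least of order $n$ times the volume bound. This is a relative of the theorem of Coxeter, Few and Rogers~\cite{CFR} on coverings by balls. Uncovered points are found by the random walk of Lovett and Meka~\cite{LM}. Discrepancy methods were applied earlier to coverings by caps by Jones and McPartlon~\cite{JM}.

Finally, we turn an arbitrary coloring into a measurable one, losing a bounded number of dimensions. Davies~\cite{Da1} proved that the ordinary and measurable chromatic numbers of $\R^n$ agree for $n\ge4$. For the sphere we use a different argument. It is based on the circle method with a highly divisible distance, in the spirit of Magyar~\cite{Ma}, and on density points, as in Falconer~\cite{Fa}.

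\section{Preliminaries}

We rescale to the unit sphere $S^n\subset\R^d$, where $d=n+1$. Define $\alpha\in(0,\pi/2)$, $\ell$ and $t$ by
$$\ell=2\sin\alpha=1/R,\qquad t=\cos2\alpha=1-\ell^2/2.$$
A subset of $S^n$ is \emph{independent} if no two of its points have inner product $t$. The condition $R<\sqrt3/2$ is equivalent to $t<1/3$.

The letters $c,C$ denote positive constants that may change from line to line. They may depend on $R$ and on other fixed parameters, but not on $n$. It suffices to treat large $n$.

Let $\mu$ be the uniform probability measure on $S^n$. Let $C(x,\phi)$ be the closed cap with center $x$ and angular radius $\phi$, and let $\Theta(\phi)$ be its measure. The isometry $\sigma_xz=2\ip zx x-z$ is the reflection of the sphere in the point $x$. For $x,z,z'\in S^n$ we have
\begin{equation}\label{refl}
|z+z'|^2=4\ip zx\ip{z'}x+|\sigma_xz-z'|^2.
\end{equation}

\begin{lemma}[see \cite{BW}]
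Let $0<\phi\le s\phi<\pi/2$. Then $\Theta(s\phi)\le s^n\Theta(\phi)$. If $n$ exceeds an absolute constant, then $S^n$ can be covered by at most $n^2\sin^{-n}\phi$ caps of radius $\phi$. Moreover, $\Theta(\phi)$ has order $n^{-1/2}\sin^n\phi$, uniformly for $\phi$ in compact subsets of $(0,\pi/2)$.
\end{lemma}

In particular, $n/\Theta(\alpha)$ has order $n^{3/2}(2R)^n$. Since $\log\sin$ is concave,
\begin{equation}\label{cap}
\Theta(\alpha+s/n)\le C\,\Theta(\alpha)\,e^{s\cot\alpha}\qquad(|s|\le n^{2/3}).
\end{equation}

\begin{lemma}[isodiametric inequality, see \cite{BS}]
A measurable subset of $S^n$ of angular diameter at most $2\phi<\pi$ has measure at most $\Theta(\phi)$.
\end{lemma}

\begin{lemma}[Beckner \cite{Be}]
Let $0<a\le1/2$, $p=1/(1-a)$, $\xi\ne0$ and $f,g\in L^p(\R^d)$. Then
$$\left|\iint f(x)g(x')e^{i\xi\ip x{x'}}dx\,dx'\right|\le
\left(\frac{a^a}{(1-a)^{1-a}}\right)^{d/2}\left(\frac{2\pi}{|\xi|}\right)^{ad}\|f\|_p\|g\|_p.$$
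\end{lemma}

We write $W_2(\nu,\nu')$ for the minimum of $(\E|Z-Z'|^2)^{1/2}$ over all couplings of $Z\sim\nu$ and $Z'\sim\nu'$.

\begin{lemma}[\v Sid\'ak \cite{Si}, Talagrand \cite{Ta}]
Let $\gamma$ be the centered Gaussian measure with covariance $aI$.

{\rm (i)} The $\gamma$-measure of a finite intersection of origin-symmetric slabs is at least the product of their measures.

{\rm (ii)} If $\nu$ is $\gamma$ conditioned on a set $\Omega$, then $W_2(\nu,\gamma)^2\le2a\log(1/\gamma(\Omega))$.
\end{lemma}

\begin{lemma}[large sieve, see \cite{Mo}]
Suppose that every interval of length $1/P$ in $\R/\Z$ contains at most $K$ of the numbers $\theta_k$. Then the matrix $(e^{2\pi i\theta_kl})_{k,\,|l|\le P}$ has operator norm $O(\sqrt{KP})$.
\end{lemma}

\section{Proof of Theorem 1}

The upper bounds are proved in Subsections 4.1 and 4.2, and the lower bound in Subsections 4.3--4.7.

\subsection{Construction of random pieces}

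Fix $\alpha'\in(\alpha,\pi/2)$. If $R>\sqrt3/2$, require also that $\sin^2\alpha'<1/3$. For $\beta\in[\alpha,\alpha']$ put
$$\rho(\beta)=\begin{cases}\Theta(\beta),&R\le\sqrt3/2,\\
\left(\frac{3\sqrt3}2\cos^2\beta\right)^{-n},&R>\sqrt3/2.\end{cases}$$
All the upper bounds in Theorem 1 amount to $\chi(S^n_R)\le Cn/\rho(\alpha)$. The estimates below are uniform in $\beta$.

Given a finite set $X\subset S^n$ of centers, define the \emph{piece} of $x\in X$ by
$$P_x=\{z\in S^n:\ \angle(z,x)<\beta,\ \ \ip z{x-x'}>|x-x'|\sin\beta\ \text{ for all }x'\in X\setminus\{x\}\}.$$
Pieces are spherically convex. Points of different pieces are at distance greater than $2\sin\beta\ge\ell$. If the inequality associated with $x'$ fails, we say that $x'$ \emph{removes} $z$. We claim that for fixed $T$,
\begin{equation}\label{kill}
\mu\{x':x'\text{ removes }z\}\le C_T\,\Theta(\beta)/\rho(\beta)\qquad\text{if }|\angle(z,x)-\beta|\le3T/n.
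\end{equation}

This is trivial for $R\le\sqrt3/2$, so let $R>\sqrt3/2$. Write $z=x\cos\psi-v\sin\psi$ with a unit vector $v\perp x$. Put $u=(x-x')/|x-x'|$, $p=\ip ux$ and $q=\ip uv$. The map $u\mapsto x'=x-2pu$ from the hemisphere $p>0$ has Jacobian $2(2p)^{n-1}$. Hence for uniform $x'$ the pair $(p,q)$ has density
$$\frac{n-1}\pi(2p)^{n-1}(1-p^2-q^2)^{(n-3)/2}\le2n\,e^{(n-3)f(p,q)},\qquad f=\log\left(2p\sqrt{1-p^2-q^2}\right).$$
If $x'$ removes $z$, then $p\cos\beta-q\sin\beta\le\sin\beta+3T/n$. The point
$$(p_0,q_0)=\left(\tfrac32\sin\beta\cos\beta,\ \tfrac12(1-3\sin^2\beta)\right)$$
lies on the line $p\cos\beta-q\sin\beta=\sin\beta$, and at this point
$$e^f=\frac{3\sqrt3}2\sin\beta\cos^2\beta,\qquad
\nabla f=\frac{2(1-3\sin^2\beta)}{3\sin\beta\cos^2\beta}\,(\cos\beta,-\sin\beta).$$
The last coefficient is bounded below by a positive constant, and the Hessian of $f$ is at most $-I$ everywhere. So integration across the line contributes $O(1/n)$, and integration along it contributes $O(n^{-1/2})$. The measure in (\ref{kill}) is therefore at most $C_Tn^{-1/2}e^{nf(p_0,q_0)}$, and Lemma 1 gives the claim.

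A \emph{layer} is the family of pieces obtained when $X$ is a Poisson process with intensity measure $c_1\frac{\rho(\beta)}{\Theta(\beta)}\mu$. The small constant $c_1$ is chosen in the next proof.

\begin{proposition}
For a sufficiently large constant $C_0$ the following holds. Let $\eta=n^{-1/2}$, $y\in S^n$, and let $Y\subset S^n$ have measure at most $e^{-C_0n}$. Take $L$ independent layers. Then the pieces $P_x$ with $\sigma_xy\notin Y$ cover $C(y,\eta)$, except with probability at most $3\cdot2^ne^{-cL\rho(\beta)}$.
\end{proposition}

\begin{proof}
Let $G$ be the set of $x$ such that $\beta-2T/n\le\angle(x,y)\le\beta-T/n$ and $\sigma_xy\notin Y$. The first condition defines an annulus of measure at least $c_T\Theta(\beta)$. On it the map $x\mapsto\sigma_xy$ is injective and has Jacobian at least $\cos^n\beta$. So for large $C_0$ the second condition discards only a fraction $o(1)$ of the annulus.

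Let $z\in C(y,2\eta)$ and let $x$ be uniform in $G$. The mean square of $\ip xz-\ip xy$ is $O(n^{-2})$, with an absolute constant. We can therefore fix $T$ so that $\beta-3T/n\le\angle(x,z)<\beta$ with probability at least $0.95$.

Call a layer useful if it has exactly one center $x$ in $G$. This has probability at least $c\rho(\beta)$. Given this event, $x$ is uniform in $G$ and the other centers form an independent Poisson process outside $G$. By (\ref{kill}), if $c_1$ is small, each $z\in C(y,2\eta)$ then lies in $P_x$ with probability at least $0.9$.

Condition on the set of useful layers. Let $J$ be their number, and consider the $J$ corresponding pieces. Call a point poor if it lies outside at least $J/4$ of them. By Hoeffding's inequality, a given point of $C(y,2\eta)$ is poor with probability at most $e^{-J/25}$.

Suppose that some $z_0\in C(y,\eta)$ lies in none of these pieces. By convexity no piece contains both $z$ and $\sigma_{z_0}z$ for $z\in C(z_0,\eta)$. So each piece misses at least half of $C(z_0,\eta)$, and at least a third of this cap is poor. This is at least a fraction $2^{-n}/3$ of $C(y,2\eta)$. By Markov's inequality this event has probability at most $3\cdot2^ne^{-J/25}$. Averaging over the binomial variable $J$ finishes the proof.
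\end{proof}

\subsection{Coloring in rounds}

Let $W_0\subset S^n$ be a maximal set with angular distances greater than $\eta$. The caps $C(y,\eta)$, $y\in W_0$, cover the sphere, and $|W_0|\le1/\Theta(\eta/2)$. Put $\eta_k=2^k\eta$.

We construct sets $W_0\supset W_1\supset\dots$ with two properties. First, before round $k$ all caps $C(y,\eta)$ with $y\in W_0\setminus W_k$ are colored. Second, for $k\ge1$ the set
$$Y_k=\bigcup_{y\in W_k}C(y,3\eta_k)$$
has measure at most $e^{-C_0n}$. Put $Y_0=\emptyset$ and $\beta_0=\alpha$. For $k\ge1$ define $\beta_k$ by $\cos^2\beta_k=\cos^2\alpha-\eta_k^2/4$. If $k\ge1$ and $W_k\ne\emptyset$, then $\Theta(3\eta_k)\le e^{-C_0n}$. We take $C_0$ so large that this forces $\beta_k\le\alpha'$. The same inequality shows that $W_k$ is eventually empty.

In round $k$ we take $L_k$ layers with $\beta=\beta_k$, and one new color for each layer. This color is given to the still uncolored points of the sets
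$$P_x\cap C(y,\eta),\qquad y\in W_k,\quad\sigma_xy\notin Y_k,$$
where $x$ runs over the centers of the layer.

Let us check that the color class is independent. Only two points $z,z'$ of the same piece $P_x$ need attention. If $k\ge1$, then $\angle(\sigma_xz,z')>3\eta_k-2\eta\ge2\eta_k$, so $|\sigma_xz-z'|\ge\eta_k$. By (\ref{refl}),
$$|z+z'|^2>4\cos^2\beta_k+\eta_k^2=4\cos^2\alpha,$$
that is, $\ip z{z'}>t$. For $k=0$ the same conclusion is immediate from (\ref{refl}).

Let $W_{k+1}$ consist of those $y\in W_k$ for which the covering in Proposition 1, with $Y=Y_k$, fails. By Lemma 1,
$$\E\,\mu(Y_{k+1})\le(12\cdot2^k)^n\cdot3\cdot2^ne^{-cL_k\rho(\beta_k)}.$$
So with $L_k=\lceil C(k+1)n/\rho(\beta_k)\rceil$ some outcome has $\mu(Y_{k+1})\le e^{-C_0n}$, and the induction continues.

Both definitions of $\rho$ give $\rho(\beta_k)\ge c\rho(\alpha)e^{c4^k}$, since $n\eta_k^2=4^k$. The number of colors is thus at most
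$$\frac{Cn}{\rho(\alpha)}\sum_{k\ge0}(k+1)e^{-c4^k}\le\frac{C'n}{\rho(\alpha)}.$$
This proves the upper bounds.

\subsection{Two sets that miss an inner product}

\begin{proposition}
For every $\e\in(0,1)$ there is $c>0$ such that the following holds for large $n$. Let $A,B\subset S^n$ be compact, and let $r=(\mu(A)\mu(B))^{1/d}\ge n^{-2}$. Suppose that $\ip z{z'}\ne s$ for all $z\in A$, $z'\in B$. Then independent uniform points $Z\in A$, $Z'\in B$ satisfy
$$\Prob\big(|\ip Z{Z'}-s|\le(1-\e)r\big)\le e^{-cn}.$$
\end{proposition}

\begin{proof}
We may assume that $|s|\le2$. Put $Q=\ip Z{Z'}-s$ and $\varphi(\xi)=\E e^{i\xi Q}$. We show that $Q$ has a very smooth density. Since this density vanishes near 0, it has to stay small on a long interval.

\emph{Step 1: decay of $\varphi$.} Let $|\xi|\ge1$ and $\delta=1/(2|\xi|)$. Let $\nu,\nu'$ be the laws of $Z,Z'$, and let $k$ be the uniform probability density on the ball of radius $\delta$ about the origin. The function $K(x)=\int k(x')e^{i\xi\ip x{x'}}dx'$ is radial, and $K(x)\ge1/2$ for $|x|\le3/2$. For $f=(\nu*k)/K$ and $g=\nu'*k$ we have
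$$\iint f(x)g(x')e^{i\xi\ip x{x'}}dx\,dx'=K_1\,\E e^{i\xi\ip Z{Z'}},$$
where $K_1\ge1/2$ is the value of $K$ on $S^n$.

Let $V_d$ be the volume of the unit ball. By convexity, the part of $S^n$ inside a ball of radius $\delta$ has area at most $dV_d\delta^{d-1}$. Hence $\nu*k\le1/(\delta V_d\mu(A))$, and $\|\nu*k\|_p\le(\delta V_d\mu(A))^{-a}$ for $p=1/(1-a)$. The same holds for $\nu'$. Now Lemma 3 and the bound $V_d^2\ge(2\pi e/d)^d/(4d)$ give
\begin{equation}\label{decay}
|\varphi(\xi)|\le16\sqrt d\,|\xi|\,e^{-d\,\omega_a(r\xi/d)}\qquad(|\xi|\ge1,\ \ 0<a\le1/2),
\end{equation}
where
$$\omega_a(\zeta)=a\log(e|\zeta|)-\frac a2\log a+\frac{1-a}2\log(1-a)=\int_0^a\log\frac{|\zeta|}{\sqrt{b(1-b)}}\,db.$$

\emph{Step 2: the positive part.} Let $a=j/d$ with an integer $3\le j\le d/2$. Then $\omega_a(r/d)\le0$, and (\ref{decay}) yields
$$\int|\xi|^{j-3}|\varphi(\xi)|\,d\xi\le C\sqrt d\,e^{-d\,\omega_a(r/d)}.$$
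So $Q$ has a density $F$ whose derivative of order $j-3$ is continuous and bounded by the right side. By compactness $F$ vanishes near 0. Therefore the function $F\cdot1_{(0,\infty)}$, which is supported in $[0,3]$, obeys the same bound. Put $\varphi_+(\xi)=\E[e^{i\xi Q};Q>0]$. Integration by parts gives
\begin{equation}\label{plus}
|\varphi_+(\xi)|\le C\sqrt d\,|\xi|^3e^{-d\,\omega_a(r\xi/d)}\qquad(\xi\ne0).
\end{equation}
Define
$$\omega(\zeta)=\max_{0\le a\le1/2}\omega_a(\zeta)=\int_0^{1/2}\log_+\frac{|\zeta|}{\sqrt{b(1-b)}}\,db.$$
If the maximum is attained at $a<3/d$, then $d\,\omega(\zeta)=O(\log d)$, and we use $|\varphi_+|\le1$. Otherwise we round $a$ down to a multiple of $1/d$ and use (\ref{plus}). The rounding changes $d\,\omega_a(\zeta)$ by at most $\log(|\zeta|\sqrt d)$. Since $r\ge n^{-2}$, in both cases
$$\log|\varphi_+(d\zeta/r)|\le C\log\big(d(2+|\zeta|)\big)-d\,\omega(\zeta).$$

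\emph{Step 3: the upper half-plane.} The function $\varphi_+$ is entire and bounded in the closed upper half-plane. So $\log|\varphi_+|$ is at most the Poisson integral of its boundary values. For fixed $\lambda>0$ this gives
$$\log\E[e^{-\lambda dQ/r};Q>0]\le C_\lambda\log d-\frac{\lambda d}\pi\int_\R\frac{\omega(\zeta)}{\zeta^2+\lambda^2}\,d\zeta.$$
Moreover,
$$\frac1\pi\int_\R\frac{\omega(\zeta)}{\zeta^2}\,d\zeta=\frac2\pi\int_0^{1/2}\frac{db}{\sqrt{b(1-b)}}=1.$$
By monotone convergence we can choose $\lambda=\lambda(\e)$ so that the expectation above is at most $d^Ce^{-\lambda d(1-\e/2)}$. Then $\Prob(0<Q\le(1-\e)r)\le d^Ce^{-\lambda d\e/2}$ by Markov's inequality. The same argument applies to $-Q$.
\end{proof}

\subsection{The structure of independent sets}

Call a compact subset of $S^n$ \emph{narrow} if all inner products between its points are at least $t-1/n$. Its angular diameter is at most $2\alpha+C/n$, so its measure is at most $C\Theta(\alpha)$ by Lemma 2 and (\ref{cap}).

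\begin{proposition}
Let $t<1/3$. There are constants $J,\kappa>0$ such that every measurable independent set $A$ is covered by at most $J$ narrow sets together with a set of measure at most $e^{-\kappa n}\Theta(\alpha)$.
\end{proposition}

\begin{proof}
By inner regularity we may assume that $A$ is compact. We have $\sin^2\alpha=\frac{1-t}2>t$ and $(t+\sin^2\alpha)^2=\left(\frac{1+t}2\right)^2>t$. So we can fix $0<r_1<r_2<\sin^2\alpha$ with
$$r_1>|t|,\qquad(t+r_1)^2>t.$$
If $\mu(A)\le r_2^{d/2}$, there is nothing to prove. Assume the opposite.

\emph{Step 1: boundedly many large caps.} For $z\in A$ let $M(z)=\{z'\in A:|\ip z{z'}-t|\le r_1\}$. Apply Proposition 2 with $B=A$ and $s=t$, and then Markov's inequality. All points $z\in A$ outside a set of measure $e^{-cn}\mu(A)$ satisfy $\mu(M(z))\le e^{-cn}\mu(A)$. Call these points good.

Choose a maximal family of good points $z_j$ with pairwise inner products at most $t-r_1<0$. Since $|\sum z_j|^2\ge0$, it has at most $J=1+1/(r_1-t)$ members. By maximality, every good point lies in some $M(z_j)$ or in some set
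$$A_j=\{z\in A:\ip z{z_j}\ge t+r_1\}.$$
Within $A_j$ all inner products are at least $2(t+r_1)^2-1$. Write this number as $t-\delta_0$. Our choice of $r_1$ gives $0<\delta_0<1-t=\ell^2/2$.

\emph{Step 2: shrinking the diameter.} Let $1/n\le\delta\le\delta_0$. Let $D$ be a compact independent set in which all inner products are at least $t-\delta$. We claim that after deleting a set of measure at most $e^{-cn}\Theta(\alpha)$ from $D$, they are all at least $t-\delta/2$.

For a unit vector $u$ choose, by continuity, a number $h$ such that the sets
$$D_u^+=\{z\in D:\ip zu\ge h\},\qquad D_u^-=\{z\in D:\ip zu\le h-\sqrt{\ell^2-2\delta}\}$$
have equal measures. Denote this measure by $r^{d/2}$. All inner products between $D_u^+$ and $D_u^-$ lie in $[t-\delta,t+\delta]$. Hence for a fixed small $\e>0$ they miss the three values $t$ and $t\pm(1+\e)\delta$, and each of them is within $(1+\e)\delta/2$ of one of these values. Applying Proposition 2 to the three values, we get
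$$r\le\frac{1+\e}{1-\e}\cdot\frac\delta2.$$
(If $r<n^{-2}$, this holds trivially.)

Define $\phi\in(0,\pi/2)$ by $\sin^2\phi=3\delta/(\ell^2+\delta)$. Cover $S^n$ by caps of radius $\phi$ as in Lemma 1, and delete $D_u^+$ and $D_u^-$ for each center $u$. The deleted measure is at most
$$2n^2\left(\frac{1+\e}{1-\e}\cdot\frac{\ell^2+\delta_0}6\right)^{n/2}.$$
Since $(\ell^2+\delta_0)/6<\ell^2/4=\sin^2\alpha$, this is at most $e^{-cn}\Theta(\alpha)$ for small $\e$.

Suppose that $z,z'\in D$ and $\ip z{z'}<t-\delta/2$. Then $|z-z'|^2>\ell^2+\delta$, so some center $u$ satisfies
$$\ip{z-z'}u\ge|z-z'|\cos\phi>\sqrt{\ell^2-2\delta}.$$
Therefore $z\in D_u^+$ or $z'\in D_u^-$. This proves the claim.

The closure of the remaining set lies in $D$, so the claim can be applied to it with $\delta/2$. After $O(\log n)$ applications each $A_j$ becomes narrow. The part of $A$ outside the resulting narrow sets has measure at most $e^{-cn}(\Theta(\alpha)+\mu(A))$. This first gives $\mu(A)\le C\Theta(\alpha)$, and then the proposition.
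\end{proof}

\subsection{Covering with narrow sets}

\begin{proposition}
For every $\kappa>0$ there is $c_2>0$ such that the following holds for large $n$. If $D_1,\dots,D_N$ are narrow and $N\Theta(\alpha)\le c_2n$, then the set $U=S^n\setminus\bigcup_iD_i$ has measure greater than $e^{-\kappa n}$.
\end{proposition}

\begin{proof}
We may assume that $\kappa\le1/2$. Suppose that $\mu(U)\le e^{-\kappa n}$. Put
$$\Delta=N\Theta(\alpha),\qquad a=\log^2n,\qquad k=\cot\alpha.$$
Near a typical point we will replace each $D_i$ by a half-space, and then avoid all these half-spaces.

For $y\in S^n$ let $\gamma_y$ be the centered Gaussian measure on $y^\perp$ with covariance $aI$. For $g\in y^\perp$ let $\pi_y(g)$ be the unit vector in the direction of $y+g/n$. Define the compact sets
$$F_i(y)=\{g\in y^\perp:\ \pi_y(g)\in D_i,\ \ \big||g|^2-an\big|\le10n\}.$$
Let $K_i(y)$ be the set of barycenters of probability measures $\nu$ on $F_i(y)$ with $W_2(\nu,\gamma_y)\le4\sqrt n$. It is compact and convex, since $W_2^2$ is convex in $\nu$, and it lies in the ball of radius $4\sqrt n$. Let $T_i(y)$ be its distance from the origin, with $T_i(y)=\infty$ if it is empty. By compactness $T_i$ is lower semicontinuous.

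\emph{Step 1: the distribution of $T_i$.} We claim that
\begin{equation}\label{T}
\sum_i\mu\{y:T_i(y)\le\tau\}\le C\Delta\,e^{k\tau-k^2a/2}\qquad(\tau\ge0).
\end{equation}
It suffices to treat $\tau\le4\sqrt n$. Let $T_i(y),T_i(y')\le\tau$, and let $\nu,\nu'$ be measures attaining these distances. Take a centered Gaussian vector $G\in\R^d$ with covariance $aI$. The projections of $G$ to $y^\perp$ and of $-G$ to $y'^\perp$ have laws $\gamma_y$ and $\gamma_{y'}$, and their sum has mean square at most $4a$. Hence we can couple $g\sim\nu$ and $g'\sim\nu'$ so that $\E|g+g'|^2\le Cn$.

The vectors $z=y+g/n$ and $z'=y'+g'/n$ have squared lengths $1+a/n+O(1/n)$, and their directions lie in the narrow set $D_i$. So their means $b,b'$ satisfy
$$|b+b'|^2\ge\E|z+z'|^2-\frac Cn\ge4\cos^2\alpha\left(1+\frac an\right)-\frac{C'}n.$$
Since $|b|$ and $|b'|$ are $1+O(1/n)$, it follows that $\angle(b,b')\le2\alpha-(ka-C)/n$. Also $\angle(y,b)$ and $\angle(y',b')$ are at most $\tau/n$. Thus the set $\{T_i\le\tau\}$ has angular diameter at most $2\alpha+(2\tau-ka+C)/n$. Lemma 2 and (\ref{cap}) give (\ref{T}).

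\emph{Step 2: the choice of $y$.} Let $\zeta$ be a standard normal variable. For $0\le s\le a$ and $j\ge0$ put
$$m_y(s,j)=\sum_i\Prob\big(\sqrt s\,|\zeta|\ge T_i(y)-j\big).$$
By (\ref{T}), the mean of $m_y(s,j)$ over $y$ is at most $C\Delta e^{kj-k^2(a-s)/2}$. By Markov's inequality we can fix $y$ such that:
\begin{itemize}
\item[(a)] $T_i(y)>2$ for all $i$;
\item[(b)] $\int_0^am_y(s,2)\,ds+\sum_{j\ge1}e^{-j^2/2}m_y(a,j+2)\le C\Delta$;
\item[(c)] $\Prob(\pi_y(G)\in U)\le10e^{-\kappa n}$ for a centered Gaussian $G\in y^\perp$ with covariance $(a+1)I$;
\item[(d)] at most $\exp(n^{2/3})$ of the sets $F_i(y)$ are nonempty.
\end{itemize}
Indeed, (a) fails on a set of measure $o(1)$ by (\ref{T}). The probability in (c) has mean $\mu(U)$ by rotation invariance. Finally, $F_i(y)\ne\emptyset$ only if $y$ is within angle $2\sqrt{a/n}$ of $D_i$. So by Lemma 2 and (\ref{cap}) the number in (d) has mean at most $C\Delta e^{2k\sqrt{an}}$.

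We now omit $y$ from the notation for $F_i,K_i,T_i$. For finite $T_i$ let $T_iv_i$ be the point of $K_i$ nearest to the origin. By convexity,
\begin{equation}\label{sep}
\ip b{v_i}\ge T_i\qquad\text{for all }b\in K_i.
\end{equation}
Below, conditions and sums that involve $v_i$ refer only to finite $T_i$.

\emph{Step 3: a random walk.} Let $B_s$ be a standard Brownian motion in $y^\perp$. Define $g_s$ by $g_0=0$ and $dg_s=\Pi_s\,dB_s$. Here $\Pi_s$ is the projection onto the orthogonal complement of those $v_i$ for which $\ip{g_s}{v_i}$ has reached $T_i-2$. This projection changes only finitely many times. Put
$$S_i=T_i-1-\ip{g_a}{v_i}\ge1,\qquad\Lambda=\int_0^a\operatorname{rank}(I-\Pi_s)\,ds.$$
Each $\ip{g_s}{v_i}$ is a Brownian motion whose clock runs at speed at most 1. By the reflection principle, it reaches a level $x$ by time $s$ with probability at most $\Prob(\sqrt s\,|\zeta|\ge x)$. So (b) gives
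$$\E|g_a-B_a|^2=\E\Lambda\le C\Delta,\qquad\E\sum_ie^{-S_i^2/2}\le C\Delta.$$
By It\^o's formula, $|g_a|^2-an+\Lambda$ has mean 0 and variance at most $2a^2n$.

Let $h$ be an independent standard Gaussian vector in $y^\perp$. If $c_2$ is small, then with probability at least $1/2$ the Brownian path satisfies
$$|g_a-B_a|^2+\sum_ie^{-S_i^2/2}\le\frac{\kappa n}{10},\qquad\big||g_a|^2-an\big|\le n,$$
and, by (c), $\Prob_h(\pi_y(B_a+h)\in U)\le100e^{-\kappa n}$.

Fix such a path. By Lemma 4(i), the inequalities
\begin{equation}\label{slabs}
|\ip h{g_a}|\le|g_a|,\qquad|\ip h{v_i}|\le S_i\ \text{ for all }i
\end{equation}
hold with probability at least $\frac12\prod_i(1-e^{-S_i^2/2})\ge\frac12e^{-\kappa n/5}$. On the other hand, $\Prob(|h|^2>4n)\le e^{-n/2}$. Shifting the Gaussian density and applying the Cauchy--Schwarz inequality, we also get
$$\Prob_h(\pi_y(g_a+h)\in U)\le e^{|g_a-B_a|^2/2}\,\Prob_h(\pi_y(B_a+h)\in U)^{1/2}\le10e^{-0.45\kappa n}.$$
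So some $h$ with $|h|^2\le4n$ satisfies (\ref{slabs}) and $\pi_y(g_a+h)\notin U$. The point $g_a+h$ is then within distance $3\sqrt n$ of $B_a$, and it belongs to one of the sets
$$F_i'=\{g\in F_i:\ip g{v_i}\le T_i-1\}\qquad(F_i'=F_i\text{ if }T_i=\infty).$$

\emph{Step 4: the contradiction.} The law of $B_a$ is $\gamma_y$. By Step 3 and (d), for some $i$ the closed $3\sqrt n$-neighborhood $\Omega$ of $F_i'$ has $\gamma_y(\Omega)\ge\frac12\exp(-n^{2/3})$. Condition $\gamma_y$ on $\Omega$ and move each point to a nearest point of $F_i'$. By Lemma 4(ii) the resulting measure $\nu$ satisfies
$$W_2(\nu,\gamma_y)\le3\sqrt n+O(\sqrt a\,n^{1/3})\le4\sqrt n.$$
Its barycenter $b$ therefore lies in $K_i$. So $T_i$ is finite, and $\ip b{v_i}\le T_i-1$. This contradicts (\ref{sep}).
\end{proof}

\subsection{The lower bound}

It remains to deal with measurability. The following statement is proved in the next subsection.

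\begin{proposition}
Let $m\ge48$ be divisible by $8$, and let $\chi(S^{m+9}_R)\le N$. Then almost all of $S^m$ is covered by $N$ measurable independent sets.
\end{proposition}

Let $R<\sqrt3/2$ and $N=\chi(S^n_R)$. Let $m$ be the largest multiple of 8 with $m+9\le n$, and write $\Theta_m$ for the cap measure in $S^m$. By Propositions 5 and 3, at most $JN$ narrow sets cover $S^m$ up to measure $N\Theta_m(\alpha)e^{-\kappa m}$. If $N\Theta_m(\alpha)\le cm$ with a small enough $c$, this contradicts Proposition 4 applied with $\kappa/2$. Since $n-m\le16$, we obtain
$$N\ge\frac{cm}{\Theta_m(\alpha)}\ge c'n^{3/2}(2R)^n,$$
which is the lower bound in Theorem 1.

\subsection{Proof of Proposition 5}

In this subsection $m$ is fixed and constants may depend on it. We write $e(x)=e^{2\pi ix}$. Let $M=j!$ and $P=M^6$, where $j\to\infty$.

\emph{Step 1: integer points.} We lift lattice points to a sphere so that the added coordinates do not affect squared distances modulo $M^2$. By the four squares theorem there is $v\in\Z^4$ with $|v|^2=M^2-1$. The vectors $b_\pm=(1,\pm v)\in\Z^5$ satisfy
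$$|b_\pm|^2\equiv0,\qquad|b_++sb_-|^2\equiv4s\pmod{M^2}\qquad(s\in\Z).$$

Take $w\in\Z^m$ with $s=P^2-|w|^2\ge P$, and take a sign. Choose $u_0\in\Z^5$ with $u_0\equiv b_++sb_-\pmod{M^2}$, as close as possible to $\pm(2\sqrt s-3M^2,0,0,0,0)$. Then $4s-|u_0|^2$ is a nonnegative multiple of $M^2$ of size $O(M^2P)$. Write it as $M^2|u_1|^2$ with $u_1\in\Z^4$, and put
$$u=(u_0,Mu_1)\in\Z^9,\qquad x=(2w,u)\in\Z^{m+9},\qquad z=(w,\pm\sqrt s)/P\in S^m.$$
Then $|x|=2P$. For two such points, $Q(x,x')=|x-x'|^2/4$ is an integer, and
\begin{equation}\label{Q}
Q(x,x')\equiv|w-w'|^2\pmod M,\qquad Q(x,x')/P^2=|z-z'|^2+o(1),
\end{equation}
with a uniform error term.

Let $D$ be the least multiple of $M$ with $D\ge\ell^2P^2$. The points $x/(2\sqrt D)$ lie on a sphere of radius at most $R$ in $\R^{m+9}$, which embeds isometrically in $S^{m+9}_R$. So our points split into $N$ classes, none of which contains a pair with $Q=D$. For a class $X$ put
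$$\varphi(\xi)=P^{-2m}\sum_{x,x'\in X}e(\xi Q(x,x')).$$
Then
\begin{equation}\label{zero}
P^2\int_0^1\varphi(\xi)e(-\xi D)\,d\xi=0.
\end{equation}

\emph{Step 2: a bound for $\varphi$.} Using the Farey dissection of order $P/10$, write $\xi=h/q+\beta/P^2$ with $(h,q)=1$, $q\le P/10$ and $|\beta|\le10P/q$. Put $H=q(1+|\beta|)\le11P$. We claim that
\begin{equation}\label{minor}
|\varphi(\xi)|\le CH^{18-m/2}\le CH^{-6}.
\end{equation}

First consider the matrix $\mathcal M=(e(-2\xi kk'))_{|k|,|k'|\le P}$. Suppose that $l$ is an integer, $|l|\le P/100$, and $\xi l$ is within $1/P$ of an integer. Both $1/P$ and $|\beta l|/P^2$ are at most $1/(10q)$. Hence $q\mid l$, and then $|\beta l|\le P$. There are $O(P/H)$ such $l$. Splitting the range of $2k$ into $O(1)$ intervals of length $P/100$, we see that Lemma 5 applies with $K=O(P/H)$. So $\|\mathcal M\|\le CPH^{-1/2}$.

We have $Q=2P^2-2\ip w{w'}-\ip u{u'}/2$. Divide $X$ into $O(H^9)$ parts according to the sign, the residue of $u$ modulo $2q$, and the cell containing $u$ in a cubic grid of side $P/(1+|\beta|)$. Within a part, $w$ determines $x$.

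Fix two parts, and let $u_*,u_*'$ be corners of their cells. On this pair of parts, $e(-\xi\ip u{u'}/2)$ is the product of a unimodular function of $u$, a unimodular function of $u'$, and
$$e\left(-\beta\ip{u-u_*}{u'-u_*'}/(2P^2)\right).$$
Each of the nine terms in the last exponent is $O(1)$. The power series therefore writes this factor as a combination of products $\psi(u)\psi'(u')$ with $|\psi|,|\psi'|\le1$, whose coefficients have bounded absolute sum. The remaining kernel $e(-2\xi\ip w{w'})$ is a submatrix of $\mathcal M^{\otimes m}$. So each pair of parts contributes at most $CP^{-2m}\|\mathcal M\|^mP^m\le CH^{-m/2}$ to $|\varphi(\xi)|$. This proves (\ref{minor}).

\emph{Step 3: passage to the limit.} Let $\widehat\Z$ be the profinite completion of $\Z$, and let $d\omega$ be the Haar probability measure on $\widehat\Z^m$. Pass to a subsequence along which, for each class $X$, the measures $P^{-m}\sum_{x\in X}\delta_{(z,w)}$ on $S^m\times\widehat\Z^m$ converge weakly. Their sum over the classes tends to $c_m|z_{m+1}|\,d\mu(z)\,d\omega$ with $c_m>0$. So the limits have bounded densities $f_1,\dots,f_N\ge0$, whose sum is positive almost everywhere.

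Fix a class, and let $f$ be its density. Let $p(\lambda)$ be the probability density of $|z-z'|^2$ for independent uniform $z,z'\in S^m$. Choose a continuous path $z_\lambda$, $0\le\lambda\le4$, in $S^m$ with $|z_0-z_\lambda|^2=\lambda$. For $\theta\in\widehat\Z^m$ put
$$G(\theta,\lambda)=p(\lambda)\int_{SO(m+1)}\int f(Oz_0,\omega)f(Oz_\lambda,\omega+\theta)\,d\omega\,dO,$$
and put $G=0$ for $\lambda\notin[0,4]$. This function is nonnegative. It is continuous, because translations act continuously on $L^2$ of a compact group. By (\ref{Q}), for fixed $h/q$ and $\beta$,
$$\varphi(h/q+\beta/P^2)\longrightarrow\iint G(\theta,\lambda)\,e\big(h|\theta|^2/q+\beta\lambda\big)\,d\theta\,d\lambda.$$
Also $q\mid D$ for large $j$, and $D/P^2\to\ell^2$. By (\ref{minor}) we may apply dominated convergence in (\ref{zero}), and then Fourier inversion in $\beta$. We obtain the absolutely convergent series
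$$\sum_{h/q\in\mathbb Q/\Z}\ \int G(\theta,\ell^2)\,e(h|\theta|^2/q)\,d\theta=0.$$
Summing over the denominators that divide $L$, and letting $L$ run through the factorials, we get
\begin{equation}\label{lim}
L\int_{\{\theta:\ |\theta|^2\equiv0\ (\mathrm{mod}\ L)\}}G(\theta,\ell^2)\,d\theta\longrightarrow0.
\end{equation}

The domain of integration has measure at least $1/L$. To see this, split $\theta$ into halves $\theta'$ and $\theta''$, and view $\theta''$ as $m/8$ quaternions. Multiplication by an integer quaternion of norm $L-1$ is a bijection modulo $L$. So $|\theta'|^2$ and $-|\theta''|^2$ are independent and identically distributed modulo $L$, and they coincide with probability at least $1/L$.

If $G(0,\ell^2)>0$, then $G(\theta,\ell^2)\ge c$ on $L_0\widehat\Z^m$ for some $L_0$. The left side of (\ref{lim}) is then at least $cL_0^{-m}$ for every $L$, which is impossible. Hence $G(0,\ell^2)=0$ for every class.

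\emph{Step 4: density points.} Since $p(\ell^2)>0$, we can fix $\omega$ such that the sets $A_i=\{z:f_i(z,\omega)>0\}$ cover almost all of $S^m$ and have the following property. Whenever $|z-z'|=\ell$, the rotations $O$ with $Oz,Oz'\in A_i$ form a null set.

If $z$ and $z'$ are Lebesgue density points of $A_i$, then most rotations in a small ball around the identity map both of them into $A_i$. So $|z-z'|\ne\ell$. Thus the sets of density points of $A_1,\dots,A_N$ are independent, and they cover almost all of $S^m$. This proves Proposition 5 and completes the proof of Theorem 1. \qed

\section{Proof of Theorem 2}

We run the argument of Subsections 4.1 and 4.2 on a flat torus. By the Minkowski--Hlawka theorem there is a lattice $\Gamma\subset\R^n$ with minimal distance 20 and covolume at most $20^nV_n$. A proper coloring of $\R^n/\Gamma$ lifts to a proper coloring of $\R^n$.

Let $\mu$ be the normalized volume on the torus. Replace caps by balls, let $\Theta(\beta)\ge(\beta/20)^n$ be the measure of a ball of radius $\beta<10$, and put $\sigma_xz=2x-z$. For $\beta\in[0.5,0.6]$ the piece $P_x$ consists of the points $z$ with $|z-x|<\beta$ and
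$$\frac{\ip{z-x}{x'-x}}{|x'-x|}<\frac{|x'-x|-1}2$$
for all other centers $x'$ within distance 3 of $x$. Pieces are convex, and points of different pieces are at distance greater than 1.

Suppose that $|z-x|<\beta$ and $x'$ removes $z$. Let $\psi$ be the angle between $z-x$ and $x'-x$, and let $\cos_+\psi=\max(\cos\psi,0)$. Then
$$|x'-x|\le1+2\beta\cos_+\psi\le(\beta+\tfrac12)(1+\cos_+\psi).$$
The function $(1+\cos\psi)\sin\psi$ has a nondegenerate maximum $3\sqrt3/4$ at $\psi=\pi/3$. By Laplace's method, the mean of $(1+\cos_+\psi)^n$ over all directions is $O((3\sqrt3/4)^n)$. In polar coordinates this shows that the centers removing $z$ form a set of measure at most $C\Theta(\beta)/\rho(\beta)$, where now
$$\rho(\beta)=\left(\frac{3\sqrt3}4\cdot\frac{\beta+1/2}\beta\right)^{-n}.$$
This replaces (\ref{kill}).

The proof of Proposition 1 applies with distances in place of angles. Indeed, the map $x\mapsto\sigma_xy$ is injective on the annulus and expands volume, and $|x-z|^2-|x-y|^2$ has mean square $O(n^{-2})$.

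In Subsection 4.2 take $\beta_0=1/2$, and $4\beta_k^2=1+\eta_k^2$ for $k\ge1$. The lower bound on $\Theta$ ensures that $\beta_k\le0.6$ while $W_k\ne\emptyset$, if $C_0$ is large. Identity (\ref{refl}) is replaced by the parallelogram law
$$|z-z'|^2=2|z-x|^2+2|z'-x|^2-|\sigma_xz-z'|^2,$$
which gives $|z-z'|<1$ for two points colored by the same piece. Finally, $\rho(\beta_k)\ge c\rho(1/2)e^{c4^k}$. So the number of colors is at most $Cn/\rho(1/2)=Cn(3\sqrt3/2)^n$. \qed

\end{document}
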